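\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\def\CC{{\mathbb C}}\def\HH{{\mathbb H}}\def\RR{{\mathbb R}}\def\ZZ{{\mathbb Z}}
\def\EE{{\mathbb E}}\def\e{\mathrm{e}}\def\i{\mathrm{i}}\def\eps{\varepsilon}
\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}\def\Tr{\operatorname{Tr}}
\def\HS{\mathrm{HS}}\def\cM{{\mathcal M}}\def\cK{{\mathcal K}}\def\cR{{\mathcal R}}
\def\cY{{\mathcal Y}}\def\cV{{\mathcal V}}\def\cZ{{\mathcal Z}}
\def\la{\langle}\def\ra{\rangle}

\begin{document}
\title[Random matrix statistics of resonances]{Random matrix statistics of resonances for singular perturbations of the Laplacian on hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

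\begin{abstract}
We perturb the Laplacian on a hyperbolic surface with one cusp by Poisson distributed delta potentials, whose number at energy $k^2$ is $k$ times a power of $\log k$. We prove that, on the scale of the mean level spacing, the scattering coefficient of the perturbed Eisenstein series converges in law to the scattering function of the Gaussian Orthogonal Ensemble with one ideally coupled channel. In particular the resonances converge to the point process predicted by the random matrix theory of chaotic scattering. The limit depends neither on the surface nor on the coupling constant.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A hyperbolic surface with a cusp has been a basic model of chaotic scattering since the work of Gutzwiller \cite{Gu}. A wave enters through the cusp and returns multiplied by the scattering coefficient of the Eisenstein series. The central prediction of the subject is that the fluctuations of the scattering data of a chaotic or disordered cavity, and the positions of its resonances, are those of a large random matrix coupled to open channels \cite{VWZ}, \cite{BS}, \cite{FS}, \cite{SFT}. The prediction has been tested extensively, but we know of no differential operator for which it has been proved.

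Delta potentials offer a way to disturb a hyperbolic surface without losing explicit formulae. Colin de Verdi\`ere \cite{CdV} studied their effect on cusp forms, and \v Seba \cite{Se} proposed them as a source of random matrix behaviour. For one delta potential Uebersch\"ar \cite{U1} constructed the perturbed Eisenstein series, computed their scattering coefficient and proved a trace formula. He observed that perturbed eigenvalues should turn into resonances, as in the conjecture of Phillips and Sarnak \cite{PS}. A single scatterer in two dimensions is asymptotically weak, and on a torus it leaves the spacing distribution unchanged \cite{RU}. For several random scatterers equidistribution of eigenfunctions was studied in \cite{U2}. In this paper we determine the local law of the scattering coefficient and of the resonances when the scatterers are numerous.

The closest rigorous results concern closed systems. Bulk universality is known for band matrices \cite{YY} and has been announced for random regular graphs \cite{OA}. For random perturbations of chaotic Schr\"odinger operators, Moy \cite{Mo} treats smoothed statistics on scales far above the level spacing. We use several ideas from this literature: the flow of the resolvent along characteristics \cite{SW}, \cite{YY}, its use for eigenstate thermalisation \cite{CEH}, and the equation for $|G|^2$ from \cite{EKYY}. The role of $L^4$ bounds on the resolvent was recognised by Black, Drogin and Hern\'andez \cite{BDH}, who reached energy scales a power below the inverse scattering time in the Anderson model. Here such bounds are propagated to within a small power of $\log k$ of the level spacing. The last steps use a theorem of Landon, Sosoe and Yau \cite{LSY} and a mean value argument of Aizenman and Warzel \cite{AW}.

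\subsection{Notation}
Let $X=\Gamma\backslash\HH$ have finite area $|X|$, where $\Gamma$ is torsion free and has one cusp, of width one at $\infty$. We write points of the cusp as $x=x_1+\i\e^r$. Fix $\alpha\in\RR$, $b_1\geq2$ and $b_2\geq b_1+4$. For large $k$ put
\begin{equation}
\ell=\log k,\qquad \lambda=\tfrac14+k^2,\qquad Y=\ell^{b_1},\qquad R=\log Y,\qquad N=k\ell^{b_2}.
\end{equation}
Let $X_Y$ be $X$ with the region $r>R$ removed. Let $\{y_j\}$ be a Poisson process of constant intensity on $X_Y$ with $N$ points on average. We consider the self-adjoint realisation of $-\Delta$ on $X\setminus\{y_j\}$ with the boundary conditions (cf. \cite{Al})
\begin{equation}\label{bc}
u(x)=c_j\big(\log d(x,y_j)+2\pi\alpha\big)+o(1),\qquad x\to y_j .
\end{equation}
The perturbed Eisenstein series is the solution of $(\Delta+s(1-s))u=0$ and \eqref{bc} whose constant term for $r>R$ is $\e^{sr}+\varphi(s)\e^{(1-s)r}$ and whose remaining part is square integrable. The scattering coefficient $\varphi$ is meromorphic and $\varphi(s)\varphi(1-s)=1$. Its poles in $\Re s<\frac12$ are the resonances.

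Constants may depend on $X,\alpha,b_1,b_2$ and on fixed exponents. An event has \emph{overwhelming probability} if it fails with probability $O(\ell^{-C})$ for every $C$.

\subsection{The random matrix model}
Let $\{\mathsf x_j\}$ be the bulk point process of the Gaussian Orthogonal Ensemble (GOE) with density one, and let $\xi_j$ be independent standard normal variables. On $\CC_+=\{\Im u>0\}$ define
\begin{equation}\label{Kinf}
K_\infty(u)=\lim_{\rho\to\infty}\frac1\pi\sum_{|\mathsf x_j|\leq\rho}\frac{\xi_j^2}{\mathsf x_j-u},\qquad
S_\infty(u)=\frac{K_\infty(u)-\i}{K_\infty(u)+\i}.
\end{equation}
Since the number variance of the GOE is logarithmic, the limit exists in mean square, and $K_\infty(\i\rho)\to\i$ in mean square as $\rho\to\infty$. The function $S_\infty$ is the scattering function of the GOE with one ideally coupled channel.

\subsection{The scattering coefficient and the resonances}
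Let $s(u)$ be the solution near $\frac12-\i k$ of $s(1-s)=\lambda+4\pi u/|X|$. Thus $u$ measures energy in units of the mean level spacing, and $u\in\CC_+$ corresponds to $\Re s>\frac12$.

\begin{thm}\label{main}
As $k\to\infty$, the random function $u\mapsto Y^{2\i k}\varphi(s(u))$ converges in law to $S_\infty$, in the topology of locally uniform convergence on $\CC_+$.
\end{thm}

\begin{cor}\label{res}
\begin{itemize}
\item[(a)] The points $u\in\CC_+$ for which $s(\bar u)$ is a resonance converge in law, in the vague topology on $\CC_+$, to the set of solutions of $K_\infty(u)=\i$.
\item[(b)] If $u\in\RR$ is drawn independently from a fixed probability density, then $\varphi(s(u))$ converges in law to the uniform distribution on the unit circle.
\end{itemize}
\end{cor}

\begin{remark}
The resonances in (a) lie at distance of order $1/k$ from the critical line. We do not exclude additional ones at distance $o(1/k)$. The number of scatterers grows with the energy; the corresponding statement for a fixed operator is not proved here.
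\end{remark}

The paper is organised as follows. Section 2 expresses $\varphi$ through a self-adjoint operator on $X_Y$. Section 3 estimates the Green function obtained when the scatterers are replaced by an absorbing potential. In Section 4 we exchange the absorption for scatterers, one at a time. Section 5 shows that the resulting eigenfunctions have Gaussian fourth moments. Section 6 uses this to replace the last few scatterers by a GOE matrix, and Section 7 proves Theorem \ref{main}.

\section{Self-adjoint extensions and the scattering coefficient}

Let $\mu$ be area divided by $|X_Y|$, and put $a=|X_Y|/4$. Unless stated otherwise, integrals, kernels and $L^p$ norms refer to the probability space $(X_Y,\mu)$. The pairing $\la\cdot,\cdot\ra$ is bilinear.

\subsection{The pseudo-Laplacian}
In the cusp write $u=\e^{r/2}\sum_nf_n(r)\e^{2\pi\i nx_1}$. Let $H^\flat$ be the pseudo-Laplacian \cite{CdV} which acts on functions with $f_0=0$ for $r>R$, with the conditions \eqref{bc} and $f_0'(R-)=0$. It is self-adjoint with compact resolvent. Put
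\[
w(u)=(k/|X_Y|)^{1/2}f_0(R-),\qquad K^\flat(z)=\la w,(H^\flat-z)^{-1}w\ra .
\]
The constant term of $(H^\flat-z)^{-1}w$ satisfies $K^\flat=kf_0(R)/f_0'(R)$. Continuing it past $R$ gives a multiple of the Eisenstein series. Hence, for $s=\frac12-\i\kappa$ and $z=s(1-s)$,
\begin{equation}\label{cayley}
Y^{2\i\kappa}\varphi(s)=\frac{\kappa K^\flat(z)-\i k}{\kappa K^\flat(z)+\i k}.
\end{equation}

It is convenient to freeze the energy above $Y$. For $\Im z>0$ let
\begin{equation}
G=G(z)=\big(H^\flat-\lambda-(z-\lambda)1_{X_Y}\big)^{-1},\qquad K(z)=\la w,G(z)w\ra .
\end{equation}
The compression of $G(z)$ to $L^2(X_Y)$ is the resolvent of a real self-adjoint operator $H$ with discrete spectrum. Its boundary condition says that each $f_n$, $n\neq0$, continues to the decaying solution at energy $\lambda$.

For $n\neq0$ let $w_n$ be the pairing, over $r>R$, with that decaying solution, normalised in $L^2$ and taken with $\cos2\pi nx_1$ for $n>0$ and $\sin2\pi nx_1$ for $n<0$. A \emph{source} is a real linear combination of $w$, the $w_n$, Dirac masses $\delta_x$ and real functions in $L^2(X_Y)$.

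\subsection{Krein's formula}
Write $G_y=G\delta_y$ and
\[
g(x)=\lim_{x'\to x}\Big\{G(x,x')+\frac{|X_Y|}{2\pi}\log d(x,x')\Big\}.
\]
We read $\la\delta_x,G\delta_x\ra$ as $g(x)$. Every source $v$ satisfies
\begin{equation}\label{ward}
\|Gv\|_2^2=\Im\la v,Gv\ra/\Im z .
\end{equation}
With $\gamma_E$ Euler's constant, put
\[
m=|X_Y|\Big(-\frac{\log(k/2)+\gamma_E}{2\pi}+\frac\i4\Big),\qquad \beta=\frac1{|X_Y|\alpha+m},\qquad D=g-m .
\]
Then $|\beta|\asymp1/\ell$ and $\Im\beta=-a|\beta|^2$. Adding a scatterer at $y$ replaces $G$ by
\begin{equation}\label{krein}
G-\tau(y)\,G_y\otimes G_y,\qquad \tau(y)=(\beta^{-1}+D(y))^{-1}.
\end{equation}
Let $T$ and $T'$ be the operators with kernels $|G(x,y)|^2$ and $G(x,y)^2$. Put $T_x=|G_x|^2$ and $U(x)=\|G_x\|_4^4$. Let $P$ be the projection onto constants and $T^\perp=(1-P)T(1-P)$. By \eqref{ward},
\begin{equation}\label{rows}
T1=(a+\Im D)/\Im z .
\end{equation}

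\section{The damped Green function}

In this section there are no scatterers, which we indicate by a subscript $0$. We take $z=\lambda+\zeta$ with
\[
\eta_0=\Im\zeta\asymp k\sigma,\qquad |\zeta|\ll\ell\eta_0,\qquad \sigma=\ell^{b_2-2}\geq Y\ell^2 .
\]
For a source $v$ let $Z(v)=\Im\la v,G_0v\ra+k^{0.51}\|G_0v\|_4^2$.

\begin{prop}\label{init}
There is a constant $C$ such that the following hold.
\begin{itemize}
\item[(a)] $|D_0|\ll1$, $\|D_0\|_2^2\ll\ell^C/k$, and $\sup_x\|G_{0,x}\|_q^q\ll_q\ell^Ck^{-2}$ for every $q\geq4$.
\item[(b)] $\|T_0^\perp\|$ and $\|T_0'\|$ are at most $(1-\gamma)a/\eta_0$, where $\gamma=\ell^{-C}$.
\item[(c)] $\la w,G_0w\ra=\i+o(1)$, $Z(w)\ll1$, $\sum_nZ(w_n)\ll\ell/Y$ and $\sum_n|\la w_n,G_0w\ra|^2\ll1/k$.
\end{itemize}
\end{prop}

In the proof we omit the bounded factor $|X_Y|$ from kernels. Write $z=\frac14+\varrho^2$, so that $\Im\varrho\asymp\sigma$. The free Green function $G^\HH(d)=\frac1{2\pi}Q_{-1/2-\i\varrho}(\cosh d)$ is $O(1+|\log kd|)$ for $d\leq1/k$, and
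\begin{equation}\label{free}
G^\HH(d)=(8\pi\varrho\sinh d)^{-1/2}\e^{\i\varrho d+\i\pi/4}\big(1+O(1/kd)\big),\qquad d\geq1/k .
\end{equation}
Its regularised value at $d=0$ is $m+O(\ell^C/k)$. Since $\sigma\geq Y\ell^2$, only the nearest image of a point of $X_Y$ contributes more than $O(k^{-100})$.

\subsection{The reflected wave}
Put $\theta_n(r)^2=1-(2\pi n\e^r/k)^2$ and $\tilde\theta_n=|\theta_n|+k^{-1/3}$. Let $\mathsf G_n(r,r')$ be the Green function of $-\partial_r^2-k^2\theta_n^2-\zeta1_{r<R}$ on $\RR$; for $n=0$ we use $r<R$ with the Neumann condition. Let $\mathsf G_n^c$ be the Green function with the potential $\zeta$ on the whole line. For $r,r'\in[R-1,R]$ define
\[
G^{\rm ref}(x,x')=\e^{(r+r')/2}\sum_n(\mathsf G_n-\mathsf G_n^c)(r,r')\,\e^{2\pi\i n(x_1-x_1')},
\]
and put $G^{\rm ref}=0$ elsewhere. We call $n$ \emph{transversal} if $\theta_n(R)^2\geq k^{-1/2}$, \emph{evanescent} if $\theta_n(R)^2\leq-k^{-1/2}$, and \emph{glancing} otherwise.

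\begin{lem}\label{refl}
We have $|G^{\rm ref}|\ll1$, $\int|G^{\rm ref}(x,x)|^2d\mu\ll\ell^C/k$ and
\[
\|G^{\rm ref}_x\|_4\ll\ell^Ck^{-1/2}\big(\e^{-c\sigma(R-r)}+(1+k^{1/2}(R-r))^{-1/4}\big).
\]
\end{lem}

\begin{proof}
Let $\mathsf G_n^0=I_{-\i k}(2\pi|n|\e^{r_<})K_{\i k}(2\pi|n|\e^{r_>})$ be the undamped Green function, $n\neq0$. The uniform Airy approximations \cite{Du} give
\begin{equation}\label{airy}
|\mathsf G_n^0(r,r')|\ll k^{-1}\big(\tilde\theta_n(r)\tilde\theta_n(r')\big)^{-1/2}.
\end{equation}
Suppose $n$ is not evanescent and $r,r'\geq R-1$. The function $\mathsf G_n(\cdot,r')$ decays at rate $\gg\sigma$ below $R-1$, and its squared $L^2(-\infty,R)$ norm is $\Im\mathsf G_n(r',r')/\eta_0$. So the resolvent identity gives
\[
|(\mathsf G_n-\mathsf G_n^0)(r,r')|\ll\ell^C\big(k\tilde\theta_n(r)\big)^{-1/2}|\mathsf G_n(r',r')|^{1/2}.
\]
Taking first $r=r'$, we find that
\begin{equation}\label{airy2}
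\text{\eqref{airy} holds for $\mathsf G_n$, and likewise for $\mathsf G_n^c$, with an extra factor $\ell^C$.}
\end{equation}

\emph{Glancing modes.} Put $h(r)=(R-r+k^{-1/2})^{-1/2}$. Then $\sum\tilde\theta_n(r)^{-1}\ll k^{1/2}h(r)$, the sum being over glancing $n$. Their contribution to $G^{\rm ref}$ is therefore $\ll\ell^Ck^{-1/2}(h(r)h(r'))^{1/2}\leq\ell^Ck^{-1/4}$. Its mean square in $x_1'$ is $\ll\ell^Ck^{-2}\sum\tilde\theta_n(r)^{-1}\tilde\theta_n(r')^{-1}$. As $\int h^2$ and $\int\tilde\theta_n^{-2}$ are $O(\ell)$, the fourth power of its $L^4$ norm in $x'$ is $\ll\ell^Ck^{-5/2}h(r)^2$. All three bounds follow for these modes.

\emph{Evanescent modes.} Put $\nu_n=k|\theta_n(R)|\geq k^{3/4}$. Above $R-c\min(1,|\theta_n(R)|^2)$ we have $-k^2\theta_n^2\geq\nu_n^2/2$, which is much larger than $|\zeta|$. The product of $\nu_n$ and the length of the part of this region below $R$ is at least a fixed power of $\nu_n$. Agmon's estimate gives
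\begin{equation}\label{agmon}
\|\mathsf G_n(r,\cdot)\|_{L^2(R,\infty)}+\|\mathsf G_n^c(r,\cdot)\|_{L^2(R,\infty)}\ll\nu_n^{-3/2},\qquad r\leq R .
\end{equation}
Hence $|\mathsf G_n-\mathsf G^c_n|\ll|\zeta|\nu_n^{-3}$. Since $\sum\nu_n^{-3}\ll k^{-7/4}$, these modes contribute $O(\ell^Ck^{-3/4})$ uniformly.

\emph{Transversal modes.} Put $\kappa_n=(k^2\theta_n^2+\zeta)^{1/2}$ and $\phi_n(r)=\kappa_n^{-1/2}\exp(\i\int_r^R\kappa_n)$. By the Liouville--Green theorem \cite[Ch. 6]{Ol}, the solution which decays at $-\infty$ is $\phi_n(1+O(\epsilon_n))$, where $\epsilon_n=k^{-1}\theta_n(R)^{-3}$. There is a second solution of the same form with the opposite phase. The solutions used on the right of $R$ have logarithmic derivative at $R$ in $\overline{\CC}_+\cup\{\infty\}$, so their reflection coefficients are bounded. Thus for $r,r'\leq R$
\begin{equation}\label{LG}
\mathsf G_n(r,r)=\frac{\i+O(\epsilon_n)}{2\kappa_n}+c_n\phi_n(r)^2,\qquad
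(\mathsf G_n-\mathsf G_n^c)(r,r')=c_n'\phi_n(r)\phi_n(r')(1+O(\epsilon_n)),
\end{equation}
with $c_n,c_n'\ll1$. We have $Y\sum(k\theta_n(R))^{-1}\ll1$ and $Y\sum\epsilon_n(k\theta_n(R))^{-1}\ll k^{-1/2}$. This gives the uniform bound and disposes of the error terms.

Split the transversal $n$ into $O(\ell)$ intervals on which $n$ has one sign and $\theta_n(R)\asymp\theta_*$. Such an interval has $O(k\theta_*^2)$ elements, and on it $\theta_n(r)\asymp\theta(r):=\theta_*+(R-r)^{1/2}$. We claim that for any $|\gamma_n|\leq1$, with $r$ integrated over $[R-1,R]$,
\begin{equation}\label{osc}
\iint\Big|\sum\gamma_n\phi_n(r)\e^{2\pi\i nx_1}\Big|^4dx_1dr\ll\ell^C\theta_*^2,\qquad
\int\Big|\sum\gamma_n\phi_n(r)^2\Big|^2dr\ll\ell^C/k .
\end{equation}
The argument is a variant of Zygmund's \cite{Zy}. The function $\phi_n$ is $\exp(\i k\int_r^R\theta_n)$ times an amplitude of size $O((k\theta)^{-1/2})$ with logarithmic derivative $O(\ell^C\theta^{-2})$. In the first integral only terms with $n_1+n_2=n_3+n_4$ survive. Since $\partial_n^2\theta_n=-(2\pi\e^r/k)^2\theta_n^{-3}$, the derivative of their phase is $\gg|n_1-n_3||n_1-n_4|/(k\theta^3)$, and it has logarithmic derivative $O(\theta^{-2})$. One integration by parts bounds each term by
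\[
\ell^Ck^{-2}\min\big(1,\,k/|(n_1-n_3)(n_1-n_4)|\big),
\]
and summation gives the first claim. In the second integral the derivative of the phase is $\gg|n^2-n'^2|/(k\theta)$. Each term is then $\ll\ell^Ck^{-2}\min(1,k/(\theta_*|n^2-n'^2|))$, which gives the second claim. Since $|\phi_n(r)|\ll(k\theta_*)^{-1/2}\e^{-c\sigma(R-r)}$, the lemma follows.
\end{proof}

Applying $G^\HH$ to a cutoff shows that a solution of the damped equation in a ball of radius $\rho$ is smaller at the centre, by a factor $k^C\e^{-c\sigma\rho}$, than its $L^2$ norm. So $G^{\rm ref}$ is negligible when $r$ or $r'$ is below $R-\frac12$. We may therefore glue the Green function of the cylinder to $G^\HH$ there and remove the error, on each side, using $\|G_0\|\leq1/\eta_0$. This yields
\begin{equation}\label{glue}
G_0(x,x')=G^\HH(d(x,x'))+G^{\rm ref}(x,x')+O(k^{-100}).
\end{equation}
In the same way $G_0w$ and $G_0w_n$ agree with their values on the cylinder, up to a relative error $O(k^{-100})$.

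\subsection{Proof of Proposition \ref{init}}
Part (a) follows from \eqref{free}, \eqref{glue} and Lemma \ref{refl}.

(b) Let $X^0\subset X_Y$ be the complement of the layer $R-r<C_1\sigma^{-1}\log\ell$, with $C_1$ to be chosen. Let $x$ lie in the layer. By \eqref{LG} and the second bound in \eqref{osc},
\[
\sum_{\theta_n(R)\geq1/2}k|\mathsf G_n(r,r)|^2\gg1/Y
\]
outside a set of $r$ of measure $\ll\ell^C/k$. For these $n$ the function $\mathsf G_n(r,\cdot)$ decays below $r$ at a rate $O(\sigma)$. By Parseval's identity we obtain
\begin{equation}\label{escape}
\int_{X^0}T_0(x,y)\,d\mu(y)\geq\ell^{-C_2}/k,\qquad C_2=C_2(C_1).
\end{equation}
Let $\mathcal N$ consist of the exceptional $x$ together with those where $|D_0|>k^{-1/4}$. Then $\mu(\mathcal N)\ll\ell^Ck^{-1/2}$, so $\|1_{\mathcal N}T_0\|_\HS\ll\ell^Ck^{-5/4}$ by (a).

Write the kernel under consideration as $\omega T_0$, with $\omega=1$ for $T_0$ and $\omega=G_0/\bar G_0$ for $T_0'$. Suppose (b) fails. Then there are unit vectors $f,h$, of mean zero when $\omega=1$, with $\Re\la f,(\omega T_0)h\ra\geq(1-\gamma)a/\eta_0$. Set them equal to zero on $\mathcal N$. By \eqref{rows} their norms remain $1-O(\gamma)$, and
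\begin{equation}\label{dir}
\iint T_0(x,y)\,|\bar f(x)-\omega(x,y)h(y)|^2\ll\gamma/\eta_0 .
\end{equation}
Let $\delta$ be the minimum of $\|\bar f-c_0\|_{L^2(X^0)}+\|h-c_0\|_{L^2(X^0)}$ over constants $c_0$ when $\omega=1$, and its value at $c_0=0$ otherwise. By Lemma \ref{refl}, replacing $G_0$ by $G^\HH$ on $X^0\times X^0$ changes the square root of the integral in \eqref{dir} by $O(\ell^{C-cC_1}k^{-1/2}\delta)$.

Cover $X^0$ by $\ell^C$ overlapping sets $\mathcal B$ of diameter $\asymp1/\sigma$ and area $\asymp\sigma^{-2}$. On $\mathcal B\times\mathcal B$ we have $|G^\HH|\gg k^{-1/2}$. If $\omega=1$, chaining these sets gives
\[
\delta\ll\ell^C\big(\gamma^{1/2}+\ell^{-cC_1}\delta\big),
\]
with $C$ independent of $C_1$. In the other case the same bound holds, because the oscillatory kernel $\e^{2\i\Re\varrho\,d(x,y)}$ has norm $o(\mu(\mathcal B))$ on $L^2(\mathcal B)$. Choose $C_1$ large, so that $\delta\ll\ell^C\gamma^{1/2}$. Now \eqref{escape} and \eqref{dir} extend the bound $\|\bar f-c_0\|\ll\ell^{C+C_2}\gamma^{1/2}$ to $X_Y\setminus\mathcal N$. If $\gamma$ is a sufficiently large negative power of $\ell$, this is impossible for a function of norm near one when $c_0=0$ or when its mean is near zero.

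(c) On the cylinder $G_0w$ is a multiple of $\e^{r/2-\i\varrho(r-R)}$ of size $O(\ell^Ck^{-1/2})$, and $\la w,G_0w\ra=\i k/\varrho$. This gives the statements about $w$.

By \eqref{airy2} and \eqref{agmon}, $|G_0w_n|$ is $\ll\ell^Ck^{-1}\tilde\theta_n^{-1/2}$, or $\ll\ell^C\nu_n^{-3/2}$ for evanescent $n$. Together with \eqref{ward}, this shows that all contributions to $\sum Z(w_n)$ are $O(k^{-c})$, except those of $\Im\la w_n,G_0w_n\ra=\int_R^\infty\Im\mathsf G_n(r,r)\,dr$ for transversal $n$. Let $f_+$ be the real solution which decays at $+\infty$, and let $m_-$ be the logarithmic derivative at $R$ of the solution used on the left. For $r>R$,
\[
\Im\mathsf G_n(r,r)=f_+(r)^2\,|\Im m_-|\,/\,|m_-f_+(R)-f_+'(R)|^2 .
\]
With or without damping, $m_-=-\i k\theta_n(R)(1+o(1))$. So $\Im\mathsf G_n(r,r)\ll\Im\mathsf G^0_n(r,r)$, and the integral is $O(\ell/k)$ by \eqref{airy}. There are $O(k/Y)$ such $n$. \qed

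\section{Bounds on the perturbed Green function}

Fix a small $b>0$. We estimate $G(z_*)$ for a Poisson process with $n_*$ points on average, where
\begin{equation}\label{adm}
N/2\leq n_*\leq N,\qquad |\Re z_*-\lambda|\leq\ell^{1/b},\qquad \ell^b\leq\eta_*:=\Im z_*\leq\ell^{1/b}.
\end{equation}
Let the points arrive at rate $|\beta|^{-2}$ during the time $0\leq t\leq t_*=|\beta|^2n_*$, and evaluate $G$ at
\[
z_t=z_*+(t-t_*)\beta/|\beta|^2,\qquad \eta=\eta_t=\Im z_t=\eta_0-at .
\]
Proposition \ref{init} applies at $t=0$.

\subsection{The flow}
Put $\eps=10^{-4}$, let $p$ be a large even integer, and put $q=4p$. We discard an arriving point $y$, and set $\tau(y)=0$, unless just before its arrival
\begin{equation}\label{good}
|D(y)|\leq1/(2|\beta|)\qquad\text{and}\qquad U(y)+\|G_y\|_q^q\leq\eta^{-3/2}.
\end{equation}
We call such $y$ \emph{good}. Let $\mathcal E$ be the set where the second condition fails, and put $e=(\tau-\beta)/|\beta|^2$. Then
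\[
|\tau|\leq2|\beta|,\qquad |e|\ll\ell,\qquad |e|\leq2|D|+|\beta|^{-1}1_{\mathcal E}.
\]
We write $e'$ for either of $\tau^2/\beta^2-1$ and $|\tau/\beta|^2-1$. Both are $O(\min(1,|e|))$. Let $\circ$ denote the pointwise product of kernels. From \eqref{krein} and $\partial_zG=G^2$ we obtain
\begin{equation}\label{flow}
\begin{aligned}
dG&=-GeG\,dt+d\cM,\qquad dD=-T'e\,dt+d\cM^D,\\
dT&=\big(T(1+e')T-2\Re(\bar G\circ GeG)\big)dt+d\cM^T,\\
dT'&=\big((\beta/|\beta|)^2\,T'(1+e')T'-2\,G\circ GeG\big)dt+d\cM^{T'},
\end{aligned}
\end{equation}
where the $\cM$'s are compensated sums of jumps. If such a sum jumps by $\beta j(y)$ when $y$ arrives, the Burkholder--Rosenthal inequality \cite{Pi}, \cite{Ku} gives, for $\nu\geq2$,
\begin{equation}\label{BR}
\EE\|\cM_t\|^{\nu}\ll_\nu\EE\Big(\int_0^t\!\!\int\|j\|^2\Big)^{\nu/2}+\EE\int_0^t\!\!\int\|j\|^{\nu}.
\end{equation}
It holds in Hilbert spaces and in the Schatten class $\mathfrak S_4$, which is $2$-smooth. Let $t^\sharp$ be the first time at which one of the following fails:
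\begin{itemize}
\item[(i)] $\|D\|_2\leq\eta^{-1/2+\eps}$,
\item[(ii)] $\|U\|_p\leq\eta^{-2+\eps}$,
\item[(iii)] $\|G-G_0\|^q_{L^q(X_Y^2)}\leq\eta^{-q/4}+k^{-11/4}$,
\item[(iv)] $\|D\|_{2p}^{2p}\leq\eta^{-p/2}+k^{-1/2}$,
\item[(v)] $\|\cM^T\|_{\mathfrak S_4}+\|\cM^{T'}\|_{\mathfrak S_4}\leq\eta^{-21/20}$.
\end{itemize}

\begin{prop}\label{local}
For large $p$, the probability that $t^\sharp\leq t_*$ or that some point is discarded is $O(\ell^{-cp})$, where $c=c(b)>0$.
\end{prop}

In particular the bounds on $D$ hold for the original operator at $z_*$ with overwhelming probability. We first draw some deterministic consequences of (i)--(v). Put $\rho_t=(\eta+\gamma\eta_0)^{-1}+\eta^{-21/20}$. For every fixed $C$ and all $t'\leq t$,
\begin{equation}\label{gron}
\exp\Big(C\int_{t'}^t\rho\Big)\ll\big(1+\eta_{t'}/(\gamma\eta_0)\big)^{C/a}\ll\eta_{t'}^{\eps/10}.
\end{equation}

\begin{lem}\label{det}
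For $t<t^\sharp$ and every source $v$ we have $\mu(\mathcal E)\ll\eta^{-p/3}+k^{-6/5}$ and
\begin{gather}
\|e\|_2\ll\eta^{-1/2+\eps},\qquad \|G\|_{L^{4/3}\to L^4}\ll\eta^{-5/8+\eps},\qquad \|GeGv\|_4\ll\eta^{-9/8+2\eps}\|Gv\|_4,\label{det1}\\
\|T-(a/\eta)P\|+\|T'\|\ll\rho_t .\label{det2}
\end{gather}
\end{lem}

\begin{proof}
The bound on $\mu(\mathcal E)$ follows from (ii), (iii) and Proposition \ref{init}(a), and it gives the bound on $e$. By (ii), $G$ maps $L^{4/3}\to L^{12}$ and $L^{12/11}\to L^4$, hence $L^{6/5}\to L^6$, with norm at most $\eta^{-1/2+\eps/4}$. Interpolation with $\|G\|\leq1/\eta$ gives the second bound in \eqref{det1}. The third follows by H\"older's inequality.

Next, $\|T\|\leq\|T\|_\HS=\|U\|_1^{1/2}\leq\eta^{-1+\eps/2}$. Therefore
\begin{equation}\label{err}
\|Te'T\|_\HS\leq\|T\|\,\|e'\|_4\|U\|_2^{1/2}\ll\eta^{-9/4+2\eps},\qquad \|\bar G\circ GeG\|_\HS\ll\eta^{-17/8+3\eps},
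\end{equation}
and similarly for $T'$. By \eqref{rows} and (i), $T=(a/\eta)P+T^\perp+O(\eta^{-3/2+\eps})$. Hence $y(t)=\max(\|T^\perp\|,\|T'\|)$ satisfies, by \eqref{flow} and (v),
\[
y(t)\leq(1-\gamma)a/\eta_0+\int_0^ty^2+C_0\eta^{-21/20}.
\]
The function $a/(\eta+\gamma\eta_0/2)+2C_0\eta^{-21/20}$ satisfies the strict reverse inequality. Indeed its first term solves $y'=y^2$ and initially exceeds $(1-\gamma)a/\eta_0$ by at least $a\gamma/(2\eta_0)$. The remaining terms of its square integrate to
\[
O\big(\eta^{-1/20}/(\gamma\eta_0)+\eta^{-11/10}\big)=o\big(\eta^{-21/20}+\gamma/\eta_0\big).
\]
This proves \eqref{det2}.
\end{proof}

\subsection{Proof of Proposition \ref{local}}
All processes are stopped at $t^\sharp$. For each of (i)--(v) we bound a moment at time $t\wedge t^\sharp$. At time $t^\sharp$ one of the five quantities reaches its threshold, so Markov's inequality on each dyadic range of $\eta$ bounds the probability of stopping.

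(v) The jump of $T$ is $-2\Re(\tau\,(G_y\otimes G_y)\circ\bar G)+|\tau|^2T_y\otimes T_y$. The kernel $(G_y\otimes G_y)\circ\bar G$ has operator norm at most $\|G\|_{L^{4/3}\to L^4}U(y)^{1/2}$, and its Hilbert--Schmidt norm is $\la T_y,TT_y\ra^{1/2}\leq\|T\|^{1/2}U(y)^{1/2}$. For good $y$ the kernel $T_y\otimes T_y$ has norm $U(y)\leq\eta^{-3/4}U(y)^{1/2}$. So the jump has $\mathfrak S_4$ norm $\ll|\beta|\eta^{-9/16+\eps}U(y)^{1/2}$, and the same holds for $T'$. By \eqref{BR} and (ii), the $2p$-th moment of the left side of (v) is $\ll\eta^{2p(-17/16+2\eps)}$.

(i) The jump of $D$ has $L^2$ norm $|\tau|U(y)^{1/2}$, so $\EE\|\cM^D\|_2^{2p}\ll\eta^{p(-1+\eps)}$. The drift has norm $\ll\rho_t(\|D\|_2+\eta^{-1/2})$. Gronwall's inequality and \eqref{gron} give $\EE\|D\|_2^{2p}\ll\eta^{2p(-1/2+3\eps/4)}$.

(ii) Let $\Phi=\|f\|_4^4$. The remainder in the first order Taylor expansion of $\|f+h\|_4^{4p}$ is
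\[
\ll\Phi^{p-1}\Big(\int|f|^2|h|^2+\|h\|_4^4\Big)+\|h\|_4^{4p}.
\]
Take $f=G_x$ and $h=-\tau(y)G(x,y)G_y$. By \eqref{good} and \eqref{det1}, the drift of $\|U\|_p^p$ is
\[
\ll\int U(x)^{p-1}\big(\la T_x,TT_x\ra+\rho_tU(x)\big)d\mu(x)+\int_{\rm good}U(y)^p\|G_y\|_q^q\,d\mu(y).
\]
The last term is at most $\eta^{-3/2}\|U\|_p^p$. By \eqref{det2} and \eqref{ward},
\[
\la T_x,TT_x\ra\ll(1+|D(x)|)^2\eta^{-3}+\rho_tU(x).
\]
Using (iv) and H\"older's inequality, we find that $F=(\EE\|U\|_p^p)^{1/p}$ satisfies $F'\ll\rho_tF+\eta^{-3}$. Hence $F\ll\eta^{-2+\eps/2}$.

(iii) Apply \eqref{BR} to $G(x,x')$ and integrate over $x,x'$. The quadratic variation has density $\ll\la T_x,T_{x'}\ra\leq(U(x)U(x'))^{1/2}$, and the drift is at most $\|e\|_2(U(x)U(x'))^{1/4}$. By (ii) these contribute $O(\eta^{-q/3})$ to $J(t)=\EE\|G-G_0\|_q^q$. The last term of \eqref{BR} has density
\[
\ll\int_{\rm good}\|G_y\|_q^{2q}\,d\mu(y)\ll\ell^Ck^{-4}+\eta^{-3/2}\|G-G_0\|_q^q .
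\]
So $J(t)\ll\eta^{-q/3}+\ell^Ck^{-3}$ by Gronwall's inequality.

(iv) For fixed $x$, the quadratic variation of $D(x)$ has density $\ll U(x)$, and its drift is at most $\|e\|_2U(x)^{1/2}$. After integration in $x$, the last term of \eqref{BR} has density $\ll\|G\|_q^q$. By (ii), (iii) and Proposition \ref{init}(a),
\begin{equation}\label{Dmom}
\EE\|D\|_{2p}^{2p}\ll\eta^{-2p/3}+\ell^C/k,
\end{equation}
where the exponent $C$ does not depend on $p$.

In all five cases the ratio of the moment to the corresponding power of the threshold is $\ll\eta^{-cp}+k^{-c}$. Finally, by \eqref{Dmom} and Lemma \ref{det}, the expected number of points discarded before $t^\sharp$ is at most
\[
|\beta|^{-2}\int_0^{t_*}\EE\,1_{t<t^\sharp}\big(\mu(\mathcal E)+|2\beta|^{2p}\|D\|_{2p}^{2p}\big)dt\ll\ell^2\eta_*^{1-p/3}+Nk^{-6/5}+\ell^{C-2p}.\qquad\qed
\]

\subsection{General sources}

\begin{prop}\label{iso}
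For sources $v,v'$, the stopped process at time $t_*$ satisfies
\[
\EE(\Im\la v,Gv\ra)^2\ll Z(v)^2,\qquad \EE|\la v,(G-G_0)v'\ra|^2\ll\eta_*^{-2/3}Z(v)Z(v').
\]
\end{prop}

\begin{proof}
Let $U_v=\|Gv\|_4^4$ and $A_v=\sup_t\EE(\Im\la v,Gv\ra)^2$. The computation in (ii), with exponent one, gives $(\EE U_v)'\ll\rho_t\EE U_v+\eta^{-3}A_v$. Hence
\[
\EE U_v\ll\ell^Ck^{-1.02}Z(v)^2+\eta^{-2+\eps}A_v .
\]
The process $\la v,Gv'\ra$ has quadratic variation of density $\ll(U_vU_{v'})^{1/2}$ and drift $\ll\eta^{-1/2+\eps}(U_vU_{v'})^{1/4}$. For $v=v'$ this gives $A_v^{1/2}\ll Z(v)+\eta_*^{-1/3}A_v^{1/2}$, which is the first claim. The second follows by inserting it.
\end{proof}

\section{Fourth moments of eigenfunctions}

Put $L=\ell^{1000}$. Let $W$ be the spectral subspace of $H$ for $[\lambda-L,\lambda+L]$, and let $\Pi$ be its projection. Then $\psi(x)=\Pi\delta_x$ is the vector of values at $x$ of the eigenfunctions in $W$. For a real symmetric operator $B$ of finite rank put
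\[
Q(B)=\int B(x,x)^2d\mu(x)-(\Tr B)^2-2\|B\|_\HS^2 .
\]
This is the quadratic form of the symmetric tensor $Q$ obtained by subtracting the three Gaussian pairings from $\int\delta_x^{\otimes4}d\mu$.

\begin{prop}\label{wick}
Let $3N/4\leq n_*\leq N$. With probability $1-o(1)$ we have $|Q(B)|\leq L^{-1}\|B\|_\HS^2$ for all real symmetric $B$ on $W$.
\end{prop}

We use the flow which ends at $z_*=\lambda+\i L$, and we write $A=\Im G$. Put $\eta_1=L^{10^5}$ and let $t_1$ be the time at which $\eta=\eta_1$. We take $b$ small and $p$ large in terms of these choices. For $\eta\leq\eta_1^2$ we have $\rho_t\ll\eta^{-21/20}$.

\begin{lem}\label{meso}
With probability $1-o(1)$, the tensor $\tilde Q=(A^{1/2})^{\otimes4}Q$ at time $t_1$ satisfies $\|\tilde Q\|_\HS^2\leq\eta_1^{-2-1/50}$.
\end{lem}

\begin{proof}
Expanding the square and using Jensen's inequality,
\begin{align*}
\|\tilde Q\|_\HS^2&=\iint A(x,y)^4-6\int(A^2)(x,x)^2+3(\Tr A^2)^2+6\Tr A^4\\
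&\leq\iint A(x,y)^4-3(\Tr A^2)^2+O(\eta^{-3}).
\end{align*}
Before $t^\sharp$ we have $\Tr A^2=\frac12\la1,(T-\Re T')1\ra=a/(2\eta)+O(\eta^{-21/20})$.

We compute the drift of $\iint A^4$ for $\eta_1\leq\eta\leq\eta_1^2$. The first order term is $O(\eta^{-25/8+3\eps})$ by \eqref{det1}. The jump terms of order three and four are $O(\eta^{-7/2+2\eps})$ by (ii). The second order term is $6\iint A^2\mathcal Q$, where
\[
\mathcal Q=\tfrac12T(1+e')T-\tfrac12\Re\big((\beta/|\beta|)^2T'(1+e')T'\big).
\]
By \eqref{det2} and \eqref{err}, the kernel $\mathcal Q$ differs from $a^2/(2\eta^2)$ by $O(\eta^{-41/20+\eps})$ in $L^2$. So the drift is $\frac32a^3\eta^{-3}+O(\eta^{-3-1/25})$. At $\eta=\eta_1^2$ we have $\iint A^4\leq\eta_1^{-4+2\eps}$. Integrating with $dt=-d\eta/a$, we get
\[
\EE\,1_{t^\sharp>t_1}\iint A^4\leq3(a/2\eta_1)^2+O(\eta_1^{-2-1/25}).
\]
Proposition \ref{local} and Markov's inequality complete the proof.
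\end{proof}

\begin{proof}[Proof of Proposition \ref{wick}]
\emph{A family of observables.} Put $c_0=10^{-3}$ and $m_1=\eta_1^{1+c_0}$. Let $\Pi_1$ be the spectral projection at time $t_1$ onto eigenvalues within $m_1$ of $\Re z_{t_1}$. We condition on the past at $t_1$. We may assume the conclusion of Lemma \ref{meso} and, by Proposition \ref{local}, that $\|\Im g\|_2\ll1$ at $\Re z_{t_1}+\i m_1$. Then $\|\Pi_1(x,x)\|_2\ll m_1$.

Let $Q_1=\sum q_iB_i'\otimes B_i'$ be the restriction of $Q$ to symmetric operators on the range of $\Pi_1$, with the $B_i'$ orthonormal. Since $A\geq\eta_1/(2m_1^2)$ on that range,
\begin{equation}\label{Q1}
\|Q_1\|_\HS\ll\eta_1^{1-6c_0},\qquad \sum|q_i|\ll\eta_1^{2-5c_0}.
\end{equation}
Consider the family consisting of the operators $B=|q_i|^{1/2}B_i'$ and the forms $B=v_x\otimes v_x$, where $v_x=\delta_x-\Pi_1\delta_x$. In what follows every quadratic quantity is summed over $i$ and integrated over $x$. For $t\geq t_1$ put
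\begin{gather*}
F=GB\bar G,\qquad F'=GBG,\qquad u(y)=F(y,y),\qquad u'(y)=F'(y,y),\\
\mathsf s=\Tr(BA)=\eta\int u,\qquad \cY=\Tr(BABA)=\eta^2\|F\|_\HS^2=\eta^2\|F'\|^2_\HS,\\
\cV=\|(1-P)u\|_2^2+\|u'\|_2^2,\qquad \cZ=\cY+\mathsf s^2+\eta^{1+c_0}\cV .
\end{gather*}

\emph{The initial value.} We claim that $\cZ\ll\eta_1^{-2c_0}$ at time $t_1$. The operators $B_i'$ contribute at most $\eta_1^{-2}\sum|q_i|$ to $\cY$ and at most $\|Q_1\|\Tr A^2$ to $\mathsf s^2$. By the definition of $Q$ they contribute
\[
\ll(2+\|Q_1\|)\eta_1^{-4}\sum|q_i|+\|Q_1\|\,\|G^2\|_\HS^2
\]
to $\cV$. All three are acceptable by \eqref{Q1}. For $B=v_x\otimes v_x$ we have $\cY=\mathsf s^2$ and $\mathsf s\leq2\eta_1^{-c_0}\Im g(x;\Re z_{t_1}+\i m_1)$. These forms contribute to $\cV$ at most a constant times
\[
\|U\|_1+\iint|G\Pi_1|^4\leq\|U\|_1+\eta_1^{-4}\Big\|\int(\Pi_1\delta_x)^{\otimes4}d\mu\Big\|_\HS^2\ll\eta_1^{-2+2c_0}.
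\]
This proves the claim.

\emph{The evolution.} By (iii), (iv) and Lemma \ref{det}, the functions $|D|$, $|e|$ and $|G|$ are $O(\eta^{-1/5})$ outside sets of measure $O(\eta^{-p/10})$. Summed over the family, $|F(y,y')|^2+|F'(y,y')|^2\leq\eta_1^C(U(y)U(y'))^{1/2}$. By H\"older's inequality the exceptional sets therefore contribute $O(\eta_1^CL^{-p/200})$ to the drift of $\cZ$. This is $O(\eta_1^{-3})$ for large $p$, and we omit these contributions.

The jump of $\mathsf s$ is $-\Im(\tau u'(y))$. The part of the jump of $\cY$ which is quadratic in that of $A$ is $O(|\tau|^2(|u(y)|^2+|u'(y)|^2))$. The first order drift of $\cY$ is $O(\eta\iint|e(y)||F(y,y')||F'(y',y)|)$. So the drift of $\cY+\mathsf s^2$ is
\[
\ll\|u\|_2^2+\|u'\|_2^2+\eta^{-6/5}\cY+\eta^{-1/2+\eps}|\mathsf s|\,\|u'\|_2\ll\eta^{-1-c_0/4}\cZ .
\]
The jump of $u(x)$ is $-2\Re(\tau G(x,y)F(y,x))+|\tau|^2u(y)T(x,y)$, and its drift is
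\[
(T(1+e')u)(x)-2\Re\int G(x,y)e(y)F(y,x)\,d\mu(y).
\]
The last integral has $L^2$ norm $\ll\eta^{-17/10}\cY^{1/2}$ by \eqref{ward}. Moreover $\|Te'u\|_2\ll\eta^{-6/5}\|u\|_2$ and $\|(1-P)Tu\|_2\ll\rho_t\cV^{1/2}+\eta^{-5/2+\eps}|\mathsf s|$. The formulae for $u'$ are the same with $F'$ and $T'$, and $\|T'\|\ll\rho_t$. Using \eqref{good} for the second order jump, we see that the drift of $\cV$ is
\[
\ll\rho_t\cV+\cV^{1/2}\big(\eta^{-17/10}\cY^{1/2}+\eta^{-11/5}|\mathsf s|\big)+\eta^{-12/5}\cY+\eta^{-7/2}\mathsf s^2\ll\eta^{-2-2c_0}\cZ .
\]
Hence the drift of $\cZ$ is $\ll\eta^{-1-c_0/4}\cZ$. By Gronwall's and Markov's inequalities, $\cY\leq\eta_1^{-c_0}=L^{-100}$ at time $t_*$ with probability $1-o(1)$.

\emph{Conclusion.} On $W$ we have $A\geq1/(2L)$. Therefore
\[
\sum|q_i|\,\|\Pi B_i'\Pi\|_\HS^2+\int|\Pi v_x|^4d\mu(x)\ll L^{-98},\qquad \int|\psi|^4d\mu\ll L^2 .
\]
Let $B$ be symmetric on $W$ with $\|B\|_\HS=1$, and put $B_1=\Pi_1B\Pi_1$. The first sum gives $|Q(B_1)|\ll L^{-98}$. Also
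\[
|B(x,x)-B_1(x,x)|\leq2|\psi(x)||\Pi v_x|+|\Pi v_x|^2,\qquad \|B-B_1\|_\HS^2\leq4\int|\Pi v_x|^2d\mu .
\]
So $|Q(B)-Q(B_1)|\ll L^{-20}$.
\end{proof}

\section{Reduction to a Gaussian model}

Put $n=\ell^{2+1/10}$ and $\Lambda=\ell^{11/100}$. Split the scatterers into independent Poisson processes with means $N-n$ and $n$. In this section $H$, $G$ and $W$ refer to the first process, and $G^{\rm fin}$, $K^{\rm fin}$ to both together.

We condition on $H$ lying in an event of probability $1-o(1)$ on which Proposition \ref{wick} and the following bounds hold. First, $\|D\|_3\ll(\Im z)^{-1/4}$ at the points $z$ named below and on a grid of unit spacing in the region $|\Re z-\lambda|\leq2L$, $\ell^b\leq\Im z\leq L^2$. This is Proposition \ref{local}. By Harnack's inequality, throughout that region
\begin{equation}\label{reg}
\Im\Tr G(z)=a+o(1),\qquad \|\Im g\|_3\ll1 .
\end{equation}
Secondly, by Proposition \ref{iso}, $\Im K\leq\log L$ at $\lambda+\i\ell$, at $\lambda+\i L$, and at the points $\lambda-n\Re\beta+\i2^j\Lambda$ with $2^j\Lambda\leq8L$.

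Let $H_W$ be the restriction of $H$ to $W$. Write $G=G_W+G_{\rm far}$, where $G_W=(H_W-z)^{-1}$, and let $w_W\in W$ represent $w$. By \eqref{reg}, $M=\dim W\asymp L$ and $\|G_{\rm far}(z)\|_\HS^2\ll1/L$ for $|z-\lambda|\leq L/2$. Also $|\Tr G_W(z)|\ll\log L$ for $\Im z\geq\ell^b$. Put
\begin{gather*}
z_2=\lambda+\i L^{1/2},\qquad \beta_1^{-1}=\Re\big(\beta^{-1}-\Tr G_W(z_2)\big),\\
t=n\beta_1^2\asymp\ell^{1/10},\qquad E=\lambda-n\beta_1,\qquad c_1=\la w,G_{\rm far}(\lambda)w\ra\in\RR .
\end{gather*}
Let $y_1,y_2,\dots$ be the new points and let $\Psi$ be the matrix with columns $\psi(y_j)$.

\begin{lem}\label{trunc}
Let $\cR(z)=(H_W+\beta_1\Psi\Psi^{\mathsf T}-z)^{-1}$. For $|z-\lambda|\leq\ell/2$ and $\Im z\geq2/\ell$ we have, in probability,
\[
K^{\rm fin}(z)=c_1+\la w_W,\cR(z)w_W\ra+o(1),\qquad \Im\Tr G^{\rm fin}(z)=\Im\Tr\cR(z)+o(1).
\]
\end{lem}

\begin{proof}
We may assume that there are at most $\ell^3$ new points. Let $\cK(z)=|X_Y|\alpha I+(G(y_i,y_j;z))$, with $g(y_i)$ on the diagonal, and let $\cK_W(z)=\beta_1^{-1}I+\Psi^{\mathsf T}G_W\Psi$. Krein's formula gives
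\begin{equation}\label{krein2}
K^{\rm fin}=K-\la\mathbf g,\cK^{-1}\mathbf g\ra,\qquad \Tr(G^{\rm fin}-G)=-\partial_z\log\det\cK,
\end{equation}
where $\mathbf g=((Gw)(y_j))_j$. The same formulae express $\cR$ through $G_W$ and $\cK_W$.

By Proposition \ref{wick}, the variance of $y\mapsto\la\psi(y),G_W\psi(y)\ra$ is at most $3\|G_W\|_\HS^2\ll1/\Im z$ when $\Im z\geq\ell^b$. So the regularised diagonal of $G_{\rm far}(z_2)$ equals $m-\Tr G_W(z_2)$ up to $O(L^{-1/8})$ in $L^2$. The off-diagonal entries have mean square $O(1/L)$. Moving from $z_2$ to the disc $|z-\lambda|\leq\ell$ changes each entry by $O(L^{-1/2})$ in mean, and $G_{\rm far}(\lambda)$ is real. Hence, with probability $1-o(1)$,
\[
\|\cK(z)-\cK_W(z)\|\leq\ell^{-100}\qquad\text{on that disc.}
\]
The same variance bound at $z_3=\lambda+\i\ell^{20}$ gives $\cK_W(z_3)=\beta_1^{-1}I+O(\log L)$, so $\|\cK_W(z_3)^{-1}\|\ll1$. Now $\cK_W^{-1}=\beta_1I-\beta_1^2\Psi^{\mathsf T}\cR\Psi$, and the resolvent identity between $z$ and $z_3$ yields $\|\cK_W(z)^{-1}\|\ll\ell^{20}/\Im z$.

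Finally, $\|G_{\rm far}w\|_2^2\ll\ell/L$, the far part of $K$ is $c_1+o(1)$, and $|\mathbf g|\leq\ell^5$ with probability $1-o(1)$. We insert these bounds into \eqref{krein2}, using Cauchy's estimate for the derivative of $\log\det(\cK\cK_W^{-1})$.
\end{proof}

Let $\Xi$ be a GOE matrix on $W$ with off-diagonal variance one and diagonal variance two, and let $\xi$ be an independent standard normal variable. Put
\[
H^G=H_W+\sqrt t\,\Xi,\qquad E'=E-\sqrt t\,\xi,\qquad K^G(\zeta)=c_1+\la w_W,(H^G-E'-\zeta)^{-1}w_W\ra .
\]

\begin{prop}\label{compare}
Let $\zeta$ range over a set of bounded cardinality with $|\zeta|\leq\Lambda$ and $\Im\zeta\gg1$. Consider a fixed function, bounded together with its first three derivatives, of the variables $K^{\rm fin}(\lambda+\zeta)$ and $\Im\Tr G^{\rm fin}(\lambda+\zeta)$. Its expectation changes by $o(1)$ if these are replaced by $K^G(\zeta)$ and $\Im\Tr(H^G-E'-\zeta)^{-1}$.
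\end{prop}

\begin{proof}
By Lemma \ref{trunc} we must compare $(H_W+V-E-\zeta)^{-1}$ for the two centred matrices $V=\beta_1\Psi\Psi^{\mathsf T}-n\beta_1I$ and $V=\sqrt t(\Xi+\xi I)$. Put
\[
\Theta=|H_W-E-\i\Lambda|^{-1},\qquad \tilde V=\Theta^{1/2}V\Theta^{1/2}.
\]
We have $|E-\lambda+n\Re\beta|\ll t\log L\ll\Lambda$. Dyadic summation of the bounds assumed above gives
\[
\Tr\Theta\ll\log L,\qquad \Tr\Theta^2\ll1/\Lambda,\qquad \int\la\psi,\Theta\psi\ra^3d\mu\ll(\log L)^3,\qquad \la w_W,\Theta w_W\ra\ll(\log L)^2 .
\]
In the Gaussian case, with or without the term $\xi I$, the noncommutative Khintchine inequality \cite{Bu} gives for $j\geq2$
\begin{equation}\label{khin}
\EE\Tr\tilde V^{2j}\ll_j\Tr(\EE\tilde V^2)^j\ll\Lambda\,(t\log L/\Lambda)^j .
\end{equation}

Suppose $\|\tilde V\|\leq\frac12$, and let $\tilde\cR(\zeta)=\Theta^{-1/2}(H_W+V-E-\zeta)^{-1}\Theta^{-1/2}$. Since $\Theta(H_W-E-\i\Lambda)$ is unitary, $\|\tilde\cR(\i\Lambda)\|\leq2$. Two applications of the resolvent identity then give $\|\tilde\cR(\zeta)\|\ll\Lambda$ for the $\zeta$ under consideration.

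Multiply the test function by $\chi(\Tr\tilde V^{40})$, where $\chi$ is smooth, equals one near zero and vanishes beyond $2^{-40}$. The product is a function of $\tilde V$ whose first three derivatives, in the Hilbert--Schmidt norm, are $O(\Lambda^7)$. We apply Lindeberg's replacement to the compound Poisson and Gaussian laws of $\tilde V$. Their covariances differ by $t(\Theta^{1/2})^{\otimes4}Q$, which has trace norm at most $tL^{-1}(\Tr\Theta)^2$ by Proposition \ref{wick}. The third order term is bounded by $n|\beta_1|^3\int\la\psi,\Theta\psi\ra^3$. So the expectations differ by
\[
\ll\Lambda^7t\,(\log L)^3(L^{-1}+\ell^{-1})=o(1).
\]
By \eqref{khin} with $j=20$, the cutoff tends to one in the Gaussian case. Taking the constant test function shows the same in the Poisson case, so the cutoff can be removed.
\end{proof}

\section{The limit of the scattering coefficient}

\subsection{Eigenvalues}
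We use the following result, which is Theorem 2.2 of \cite{LSY}.

\begin{thm}[Landon, Sosoe and Yau]\label{lsy}
Let $V$ be a real diagonal $M\times M$ matrix with $\|V\|\leq M^C$, and let $m_V(z)=M^{-1}\Tr(V-z)^{-1}$. Suppose that $M^{\delta-1}\leq\mathsf g\leq M^{-\delta}$, $\mathsf h\leq M^{-\delta}$ and $\mathsf gM^\delta\leq\mathsf t\leq M^{-\delta}\mathsf h^2$ for some $\delta>0$. Suppose also that $\Im m_V(\mathsf e+\i\eta)\asymp1$ for $|\mathsf e|\leq\mathsf h$ and $\mathsf g\leq\eta\leq10$. Let $\rho_{\mathsf t}$ be the density of the free convolution of the spectral distribution of $V$ with the semicircle law of variance $\mathsf t$. Then for $|\mathsf e|\leq\mathsf h/2$ the correlation functions of $V+(\mathsf t/M)^{1/2}\Xi$ at $\mathsf e$, rescaled by $M\rho_{\mathsf t}(\mathsf e)$, converge against smooth compactly supported functions to those of the GOE bulk process.
\end{thm}

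We condition on $\xi$, which we may assume to be at most $\ell$ in absolute value, and take
\[
V=(H_W-\lambda)/M,\quad \mathsf t=t/M,\quad \mathsf g=\ell^{1/20}/M,\quad \mathsf h=M^{-1/4},\quad \mathsf e=(E'-\lambda)/M .
\]
The hypotheses follow from \eqref{reg}, which also gives $\Im m_V=a+o(1)$ when $\mathsf g\leq\eta=o(1)$.

We have $\pi\rho_{\mathsf t}(\mathsf e)=\Im m_V(\omega)$, where $\omega=\mathsf e+\mathsf tm_V(\omega)$ and $\mathsf tM^{-1}\Tr|V-\omega|^{-2}\leq1$. This inequality gives $|\omega-\mathsf e|\leq\mathsf t^{1/2}$. It excludes $\Im\omega<\mathsf g$, since $\mathsf t/\mathsf g\to\infty$. Hence $\rho_{\mathsf t}(\mathsf e)=a/\pi+o(1)$. The GOE process is determined by its correlation functions. So the eigenvalues of $(a/\pi)(H^G-E')$ converge in law to $\{\mathsf x_j\}$. Note that $a/\pi\to|X|/4\pi$.

\subsection{Eigenvectors}
Put $h=\ell^{1/100}$ and $\eta'=\ell^{1/200}$. Propositions \ref{init}(c), \ref{local} and \ref{iso} with $n_*=N$, followed by Proposition \ref{compare}, show that in probability
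\begin{equation}\label{mesoG}
K^G(\zeta)=\i+o(1),\qquad \Im\Tr(H^G-E'-\zeta)^{-1}=a+o(1),\qquad \zeta\in\{\i\eta',\i h\}.
\end{equation}

\begin{lem}\label{gauss}
The spectral measure of $u\mapsto K^G(\pi u/a)$ converges vaguely in law to $\pi^{-1}\sum\xi_j^2\delta_{\mathsf x_j}$.
\end{lem}

\begin{proof}
Let $\mathbf x=(x_j)$ be the ordered eigenvalues of $H^G$ and $u_j$ its eigenvectors. Given $\mathbf x$, the frame $(u_j)$ has law $\mathbb P_{\mathbf x}$ with density
\[
\exp\Big(\frac1{2t}\sum_jx_j\la u_j,H_Wu_j\ra-\Phi(\mathbf x)\Big)
\]
with respect to Haar measure. The normalising function $\Phi$ is convex and symmetric. Hence $d_j=2t\,\partial_j\Phi=\EE[\la u_j,H_Wu_j\ra\mid\mathbf x]$ increases with $j$.

Let $J=\{j:|x_j-E'|\leq h\}$. By \eqref{mesoG} we may assume $|J|\ll h$. Let $\bar{\mathbf x}$ be obtained by replacing the $x_j$, $j\in J$, by their mean. The law $\mathbb P_{\bar{\mathbf x}}$ is invariant under rotations of $(u_j)_{j\in J}$. The sum of the two relative entropies of $\mathbb P_{\mathbf x}$ and $\mathbb P_{\bar{\mathbf x}}$ is
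\begin{equation}\label{entropy}
\la\nabla\Phi(\mathbf x)-\nabla\Phi(\bar{\mathbf x}),\mathbf x-\bar{\mathbf x}\ra\ll h^2t^{-1}(d_{\max J}-d_{\min J}).
\end{equation}

Take $V=\sqrt t\,\Xi$ in the notation of Proposition \ref{compare}. By \eqref{khin}, $\|\tilde V\|\leq\frac12$ with overwhelming probability. On this event, if $|x_j-E|\leq\Lambda$, then
\[
\Theta^{-1/2}u_j=(x_j-E-\i\Lambda)\,\tilde\cR(\i\Lambda)\Theta^{1/2}u_j
\]
has norm $O(\Lambda^{1/2})$. So with probability $1-o(1)$ we have $|d_j-E|\ll\Lambda$ for all these $j$. We may assume $\sqrt t\,|\xi|\leq\Lambda/2$. As $\xi$ is independent of $H^G$, a given index belongs to $J$ with conditional probability $O(h/\sqrt t)$. Summing the increments of $d_j$, we find that the mean of \eqref{entropy} over $\xi$ is $\ll h^3\Lambda t^{-3/2}\ll\ell^{-1/100}$.

By Pinsker's inequality we may therefore replace $\mathbb P_{\mathbf x}$ by $\mathbb P_{\bar{\mathbf x}}$, at a cost $o(1)$ in total variation. Then $\la w_W,u_j\ra=c_J\xi_j$ for $j\in J$, where the $\xi_j$ are standard normal, independent of each other and of $\mathbf x$ and $\xi$, and $c_J$ is a random scalar.

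Put $p_j=\Im(x_j-E'-\i\eta')^{-1}\leq1/\eta'$. By \eqref{mesoG} at $\i h$, the indices outside $J$ contribute $O(\eta'/h)$ to the imaginary parts in \eqref{mesoG} at $\i\eta'$. Thus
\[
c_J^2\sum_{j\in J}\xi_j^2p_j=1+o(1),\qquad \sum_{j\in J}p_j=a+o(1).
\]
The law of large numbers gives $c_J^2=1/a+o(1)$. Together with the convergence of the eigenvalues this proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
The holomorphic maps from $\CC_+$ to the closed unit disc form a compact space. Pass to a subsequence along which $(K^G-\i)/(K^G+\i)$, evaluated at $\pi u/a$, converges in law to some $S_*(u)$.

Let $f$ be holomorphic in the disc and continuous on its closure, and put $F(\zeta)=\EE f\big((K^G(\zeta)-\i)/(K^G(\zeta)+\i)\big)$. Because of the Gaussian shift in $E'$, we have $|F(\zeta+x)-F(\zeta)|\ll|x|/\sqrt t$ for real $x$. Since $\eta'=o(\sqrt t)$, Poisson's formula gives $F(\zeta)=F(\i\eta')+o(1)$ for fixed $\zeta\in\CC_+$. By \eqref{mesoG},
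\begin{equation}\label{mean}
\EE f(S_*(u))=f(0).
\end{equation}
Taking $f(S)=((1+S)/2)^j$ with $j\to\infty$ shows that $S_*\not\equiv1$ almost surely. So $K_*=\i(1+S_*)/(1-S_*)$ is a Herglotz function, and its spectral measure is given by Lemma \ref{gauss}. It follows that $K_*(u)=K_\infty(u)+C_0+C_1u$, with random $C_0\in\RR$ and $C_1\geq0$.

By bounded approximation, \eqref{mean} gives $\EE\,\e^{\i\nu K_*(\i\rho)}=\e^{-\nu}$ for all $\nu,\rho>0$. Letting $\rho\to\infty$, we get $\EE\,\e^{\i\nu C_0}1_{C_1=0}=1$ for all $\nu>0$. Hence $C_0=C_1=0$. By Proposition \ref{compare}, $K^{\rm fin}(\lambda+\pi u/a)$ converges in law to $K_\infty(u)$.

It remains to release the energy above $Y$. From now on $G$ and $K$ refer to all $N$ scatterers. Let $z=\lambda+\zeta$ with $\zeta\in\CC_+$ fixed. The resolvent identity and the Cauchy--Schwarz inequality give
\begin{equation}\label{release}
|K^\flat(z)-K(z)|^2\leq\frac{|\zeta|^2}{\Im\zeta}\,\Im K^\flat(z)\sum_n|\la w_n,G(z)w\ra|^2 .
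\end{equation}
With $z'=\lambda+\i\ell^{1/2}$, the resolvent identity and \eqref{ward} bound the sum by a constant times
\[
\sum_n|\la w_n,G(z')w\ra|^2+\ell^{1/2}\,\Im K(z)\sum_n\Im\la w_n,G(z')w_n\ra .
\]
By Propositions \ref{iso} and \ref{init}(c), both sums are $O(\ell/Y)$ in probability. Since $Y\geq\ell^2$ and $K(z)$ is tight, \eqref{release} shows that $K^\flat(z)-K(z)\to0$ in probability. The theorem now follows from \eqref{cayley}, because $\kappa/k\to1$ and $Y^{2\i(\kappa-k)}\to1$ locally uniformly in $u$. \qed

\subsection{Proof of Corollary \ref{res}}
By the functional equation, $s(\bar u)$ is a pole of $\varphi$ exactly when $s(u)$ is a zero, and the multiplicities agree. Since $S_\infty\not\equiv0$, part (a) follows from Hurwitz's theorem.

For (b), let $S^\flat=(K^\flat-\i)/(K^\flat+\i)$, viewed as a function of $u$. It is bounded and holomorphic in $\CC_+$, and unimodular on $\RR$. By \eqref{mean}, $\EE S^\flat(u)^j\to0$ for $u\in\CC_+$ and $j\geq1$. Poisson's formula and the density of the span of the Poisson kernels in $L^1(\RR)$ give $\EE\int S^\flat(u)^jf(u)\,du\to0$ for every $f\in L^1(\RR)$. By \eqref{cayley}, $Y^{2\i k}\varphi(s(u))-S^\flat(u)\to0$ locally uniformly on $\RR$, and the claim follows. \qed

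\end{document}
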